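# A quarter-pinching sphere theorem for definite connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fine, Krasnov and Panov conjectured that every positive definite SO(3)-connection over a closed 4-manifold deforms to a critical point of the pure connection action, so that the manifold is $S^4$ or $\overline{\mathbb{CP}}{}^2$. We prove this for all connections with pointwise quarter-pinched curvature, by showing that a parabolic flow exists for all time and converges. Without any pinching, the flow converges unless it becomes singular by time $1/2$.

## 1. Introduction

Let $X$ be a closed connected 4-manifold. Let $A$ be a connection in an SO(3)-bundle $E\to X$, with curvature forms $F_1,F_2,F_3$ in a local orthonormal frame. For a local volume form $\nu$, put $M_{ij}=F_i\wedge F_j/\nu$.

The connection is *definite* if $M$ is everywhere definite. We then orient $X$ so that $M>0$. A definite connection has a sign (see §2), and it induces a symplectic form on the unit sphere bundle $Z$ of $E$. It is *perfect* if $M$ is a multiple of the identity. Perfect connections correspond to anti-self-dual Einstein metrics of nonzero scalar curvature. They are exactly the connections at which the action $S(A)\propto\int(\operatorname{tr}\sqrt M)^2\nu$ attains its topological upper bound [FKP, §2].

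Fine, Krasnov and Panov conjecture that every positive definite connection deforms, through such connections, to a critical point of $S$ [FKP, Conjecture 4.16]. This implies the "gauge theoretic sphere conjecture" of [FP1] and [FKP, Conjecture 4.8]: $X$ is $S^4$ or $\overline{\mathbb{CP}}{}^2$, and $Z$ is $\mathbb{CP}^3$ or the flag manifold $F(\mathbb C^3)$.

### Previous results

- [FKP] proves the sphere conjecture when $A$ is already a critical point of $S$ (Theorem 4.14). Towards the general case, it proves that the Hessian of $S$ is elliptic modulo gauge (Theorem 5.1) and that the gradient flow exists for short time (Theorem 5.18).
- Fine [F1] proves that a related flow converges if it starts sufficiently close to a given perfect connection.
- Fine and Panov [FP2] determine the diffeomorphism type of $X$ when $A$ has a circle symmetry.
- The Hessian theorem was sharpened at negative critical points in [FKS]; see also [St]. These results are local, near a given Einstein metric.
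- For the analogous flow of triples of symplectic forms, Fine and Yao prove extension under a torsion bound [FY1]. They prove long-time existence when $M$ is sufficiently close to a multiple of the identity [FY2]. Their convergence theorems assume further geometric bounds.

To my knowledge, the sphere conjecture has not been proved under any pointwise pinching condition on $M$, however tight.

### New results

**Theorem A.** *Let $A$ be a positive definite connection over a closed connected 4-manifold $X$. Suppose that at every point*
$$(\operatorname{tr}M)^3<55\det M. \tag{P}$$
*This holds in particular if $\lambda_{\min}(M)\ge\frac14\lambda_{\max}(M)$ at every point.*

*Then $A$ deforms smoothly through positive definite connections to a perfect connection, and so to a global maximum of $S$. The manifold $X$ is diffeomorphic to $S^4$ or $\overline{\mathbb{CP}}{}^2$. Correspondingly, $Z$ is symplectomorphic to the standard $\mathbb{CP}^3$ or $F(\mathbb C^3)$.*

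Thus an open algebraic inequality replaces the Einstein equation in [FKP, Theorem 4.14]. Nothing is assumed about $X$, about symmetry, or about derivatives of the curvature.

To see that quarter-pinching implies (P), note that $(m_1+m_2+m_3)^3/(m_1m_2m_3)$ is convex in the variables $\log m_i$. Its maximum on $[1,4]^3$ is therefore attained at a vertex, and equals $54$.

Define a volume form $\mu$ and a section $Q$ of $S^2E$ by
$$F_i\wedge F_j=2Q_{ij}\,\mu,\qquad \det Q=1.$$
Let $g$ be the metric with volume form $\mu$ for which $F$ is self-dual. We use the flow
$$\partial_tA=Q\,d_A^*(Q^{-1}F). \tag{1}$$
This is a non-abelian version of the flow of [FY1]. It differs from the gradient flow of $S$.

**Theorem B.** *Every positive definite connection over $X$ is the initial value of a solution of (1). Let $[0,T)$ be the interval of existence of a maximal solution.*

1. *The quantity $\max_X\lambda_{\max}(Q)$ is non-increasing and is at most $\coth^2(2t)$.*
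2. *Either $T=\infty$ and $A(t)$ converges exponentially in $C^\infty$ to a perfect connection, or $T\le\frac12$ and $|\nabla Q|$ is unbounded.*
3. *If $A(0)$ satisfies (P), the first alternative holds.*

I do not exclude the second alternative for unpinched data, so the unrestricted conjectures are not settled here.

There is also a Riemannian consequence. On an oriented Riemannian 4-manifold, put $R_+=\frac{s}{12}+W^+$ and $D=R_+^2-\operatorname{Ric}_0^*\operatorname{Ric}_0\in\operatorname{End}\Lambda^+$. The Levi-Civita connection on $\Lambda^+$ has $M$ proportional to $D$. It is positive definite if $D>0$ and $\det R_+>0$ [FKP, Theorem 4.9]. Theorem A gives:

**Corollary C.** *A closed connected oriented Riemannian 4-manifold with $D>0$, $\det R_+>0$ and $(\operatorname{tr}D)^3<55\det D$ is diffeomorphic to $S^4$ or $\overline{\mathbb{CP}}{}^2$.*

There is no hypothesis on $W^-$. For $D>0$ and $R_+>0$, it was known that $X$ is homeomorphic to a connected sum of at most three copies of $\overline{\mathbb{CP}}{}^2$ [FP1], and that $X$ is standard if also $W^+=0$ [FKP, Theorem 4.12].

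The main new ingredients are the maximum principles of §3 and the gradient estimate of §4. The latter combines a heat-kernel argument of Bakry–Émery type with Widman's hole-filling idea. Section 5 adapts the blow-up strategy of [FY1], including G. Chen's use of Perelman's entropy for perturbed Ricci flows [Ch]. A different exclusion of bubbles for definite connections appears in [F2].

## 2. The flow

We use oriented orthonormal frames of $E$, with the conventions
$$d_A\xi=d\xi-A\times\xi,\qquad F_i=dA_i-\tfrac12\epsilon_{ijk}A_j\wedge A_k,\qquad d_A^2\xi=-F\times\xi .$$
Repeated indices are summed in this section. The derivative $\nabla$ couples $A$ with the Levi-Civita connection of $g$. We write $\Delta=\operatorname{tr}\nabla^2$ and $L=\partial_t-\Delta$.

Put $\Sigma=Q^{-1/2}F$, and let $J_i\theta=*(\theta\wedge\Sigma_i)$ on 1-forms. The $J_i$ are anticommuting orthogonal complex structures. The connection is *positive* when $J_1J_2=J_3$, as holds for $\Lambda^+$ of the round sphere. We assume this from now on. Any unit covector $e^0$ then gives an oriented orthonormal coframe $e^0$, $e^i=J_ie^0$, in which $\Sigma_1=e^{01}+e^{23}$ and cyclically.

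Define
$$P=Q^{-1/2}(\nabla Q)Q^{-1/2},\qquad \tau_i=J_kP_{ik}.$$
The matrix of 1-forms $P$ is symmetric and trace-free, so $J_i\tau_i=0$. By the Bianchi identity, the right side of (1) is
$$\alpha:=*(\nabla Q\wedge Q^{-1}F)=Q^{1/2}\tau .$$

The abelian analogues of the following equations are studied in [FY1]. The exact constants matter here, so we derive them in full.

**Proposition 1.** *Along (1),*
$$LQ=Q^{1/2}NQ^{1/2}+6I-2(\operatorname{tr}Q^{-1})Q, \tag{2}$$
*where $N_{ij}=\langle\tau_i,\tau_j\rangle-\langle P_{ik},P_{jk}\rangle-\frac13|\tau|^2\delta_{ij}$, and*
$$(\partial_tg+2\operatorname{Ric})(v,v)=\tfrac12|P(v)|^2+|\tau(v)|^2+\big(2\operatorname{tr}Q^{-1}-\tfrac13|\tau|^2\big)|v|^2. \tag{3}$$
*The scalar curvature is $R=\frac14|P|^2-\frac12|\tau|^2+4\operatorname{tr}Q^{-1}$. Moreover, $\nabla\Sigma$ and $\nabla F$ are linear in $\nabla Q$, with coefficients smooth in $Q$ and $\Sigma$.*

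*Proof of (2).* The quaternion relations give
$$J_k\theta\wedge\Sigma_j=\delta_{jk}*\theta+\epsilon_{jkc}\,\theta\wedge\Sigma_c.$$
Since $\det Q=1$, it follows that
$$\alpha_i\wedge F_j=*\nabla Q_{ij}+\epsilon_{akc}Q_{ja}\nabla Q_{ik}\wedge F_c. \tag{4}$$
Applying $d_A$ gives
$$(d_A\alpha)_i\wedge F_j=(\Delta Q_{ij})\mu+\epsilon_{akc}\nabla Q_{ja}\wedge\nabla Q_{ik}\wedge F_c+\epsilon_{akc}Q_{ja}(d_A^2Q)_{ik}\wedge F_c .$$

Substitute (4) into $\langle\alpha_i,\alpha_j\rangle\mu=(Q^{-1})_{bl}\nabla Q_{jb}\wedge\alpha_i\wedge F_l$. This shows that the middle term equals
$$\big(\langle\alpha_i,\alpha_j\rangle-(Q^{-1})_{bl}\langle\nabla Q_{jb},\nabla Q_{il}\rangle\big)\mu .$$
Next, $(d_A^2Q)_{ik}=-\epsilon_{ibe}F_bQ_{ek}-\epsilon_{kbe}F_bQ_{ie}$. So the last term is the $(i,j)$ entry of
$$\big(4I-2(\operatorname{tr}Q)Q^2+2Q^3\big)\mu=\big(6I-2(\operatorname{tr}Q^{-1})Q\big)\mu,$$
by Cayley–Hamilton.

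The total is symmetric in $i,j$, so it equals $\partial_t(Q_{ij}\mu)$. From $\det Q=1$ we have $\operatorname{tr}(Q^{-1}\partial_tQ)=0$ and $\operatorname{tr}(Q^{-1}\Delta Q)=|P|^2$. Tracing against $Q^{-1}$ therefore gives $\partial_t\mu=\frac13|\tau|^2\mu$, and (2) follows.

*Proof of the remaining statements.* Write
$$Q^{-1/2}\circ d_A\circ Q^{1/2}=d_a+\tfrac12P\wedge,$$
where $a$ is a metric connection and $a-A$ is linear in $\nabla Q$. Take the skew part of the curvature of both sides. At a point where $Q=\operatorname{diag}(q_i)$, this gives
$$(F_a)_1=\tfrac12(q_2^{-1}+q_3^{-1})\Sigma_1-\tfrac14P_{2k}\wedge P_{3k},$$
and cyclically.

The Bianchi identity gives $*d_a\Sigma=-\frac12\tau$. The identity $J_i\tau_i=0$ gives $*(\epsilon_{ijk}\tau_j\wedge\Sigma_k)=\tau_i$. Hence $\Gamma=a-\frac12\tau$ satisfies $d_\Gamma\Sigma=0$. It follows that $\Sigma$ identifies $\Gamma$ with the Levi-Civita connection of $\Lambda^+$ [FKP, §2.4]. This proves the claim about $\nabla\Sigma$ and $\nabla F$.

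The form $(F_\Gamma)_i$ is the Riemann curvature operator applied to $\Sigma_i$. The first Bianchi identity therefore gives
$$\operatorname{Ric}(e_0,e_0)=(F_\Gamma)_i(e_0,e_i).$$
Differentiating the identity $g(v,v)\mu=\frac16\epsilon_{ijk}\,\iota_vF_i\wedge\iota_vF_j\wedge F_k$ gives
$$\partial_tg(e_0,e_0)+\tfrac13|\tau|^2=(Q^{-1/2}d_A\alpha)_i(e_0,e_i).$$

So we must compute $\Omega_i(e_0,e_i)$, where $\Omega=Q^{-1/2}d_A\alpha+2F_\Gamma$. The terms $d_a\tau$ cancel, leaving
$$\Omega_i=\big((\operatorname{tr}Q^{-1})\Sigma-Q^{-1}\Sigma\big)_i-\tfrac14\epsilon_{iab}P_{ak}\wedge P_{bk}+\tfrac12P_{ik}\wedge\tau_k-\tfrac14\epsilon_{iab}\tau_a\wedge\tau_b .$$
Put $H=P(e_0)$, $y_i=P_{ik}(e_k)$ and $V_{il}=\epsilon_{lkm}P_{ik}(e_m)$. Then
$$\tau_i(e_0)=-y_i,\qquad \tau_i(e_l)=H_{il}+V_{il},\qquad \epsilon_{ail}V_{il}=y_a .$$
The four terms of $\Omega_i(e_0,e_i)$ are, in order,
$$2\operatorname{tr}Q^{-1},\qquad-\tfrac12\langle H,V\rangle,\qquad\tfrac12\big(|H|^2+\langle H,V\rangle+|y|^2\big),\qquad\tfrac12|y|^2 .$$
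Adding them proves (3). The trace of (3), with $\operatorname{tr}_g\partial_tg=\frac23|\tau|^2$, gives the formula for $R$. ∎

**Proposition 2.** *The flow (1) has a smooth short-time solution from any positive definite $A_0$.*

*Proof.* We use DeTurck's trick. Let $W=\operatorname{tr}_g(\nabla^g-\nabla^{g_0})$ and consider
$$\partial_tA=\alpha+\iota_WF-d_A\,d_{A_0}^*(A-A_0), \tag{5}$$
where the last adjoint uses $g_0$. This is a quasilinear second-order system. We compute its symbol at $A_0$ and a unit covector $\eta$, normalised so that $\Delta$ has symbol $1$.

A variation $b\in\Lambda^1\otimes E$ gives $\delta F=\eta\wedge b$, whose self-dual part is arbitrary. So $b\mapsto\delta Q$ has rank 5. Its kernel contains, and hence equals, the 7-dimensional space
$$V_2=V_1\oplus\{\iota_vF\},\qquad\text{where } V_1=\{\eta\otimes\xi\}.$$

- The symbol of the last term of (5) takes values in $V_1$ and is the identity there. The other two terms have zero symbol on $V_1$.
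- For $b=\iota_vF$ we have $\delta Q=0$ and $\delta g=\eta\otimes v^\flat+v^\flat\otimes\eta$, so $\delta W=v$. The symbol is therefore the identity on $V_2/V_1$.
- By (4), $\eta\wedge\delta\alpha_i\wedge F_j=\delta Q_{ij}\,\mu$. The symbol is therefore the identity on $(\Lambda^1\otimes E)/V_2$.

All eigenvalues of the symbol equal 1. Thus (5) is parabolic in the sense of Petrovskii, and has a smooth short-time solution [E]. Its last two terms are the Lie derivative of $A$ along an invariant vector field on the frame bundle. Pulling back by the flow of the opposite vector field gives a solution of (1). ∎

## 3. Maximum principles

From now on sums are written explicitly, and $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. In any oriented orthonormal frame of $E$, put
$$p_i=P_{ii},\qquad b_k=-J_kP_{ij},\qquad z_i=-J_i\tau_i=p_i+b_k-b_j,$$
$$n_i=|p_i|^2+|b_j|^2+|b_k|^2 .$$
Then $\sum z_i=0$, $\sum|z_i|^2=|\tau|^2$ and $\sum n_i=|P|^2$. We have
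$$|z_i|^2\le\tfrac23|\tau|^2,\qquad |z_i|^2\le3n_i,\qquad |\tau|^2\le\tfrac52|P|^2. \tag{6}$$
The first two inequalities are immediate. For the third, apply Cauchy–Schwarz to
$$|\tau|^2=\sum\langle z_i,p_i\rangle+\sum\langle z_i-z_j,b_k\rangle,$$
using $\sum|z_i-z_j|^2=3|\tau|^2$ and $|P|^2=\sum|p_i|^2+2\sum|b_k|^2$. The first inequality also gives
$$N_{ii}=|z_i|^2-n_i-\tfrac13|\tau|^2\le\tfrac12|z_i|^2-n_i. \tag{7}$$

*Proof of Theorem B(1).* Let $\lambda(t)\ge1$ be the maximum of $Q(v,v)$ over unit vectors $v\in E$. At a maximising point, diagonalise $Q$ with $v$ as the first frame vector. There $p_1=0$ and $(\Delta Q)_{11}\le0$. By (7),
$$N_{11}\le\tfrac12|b_3-b_2|^2-|b_2|^2-|b_3|^2\le0 .$$
So (2) gives, in the sense of upper Dini derivatives,
$$\lambda'\le4-2\lambda(q_2^{-1}+q_3^{-1})\le4-4\lambda^{3/2}\le-4\sqrt\lambda\,(\lambda-1).$$
The function $\coth^2(2t)$ solves the corresponding equation and tends to infinity as $t\to0$. The result follows by comparison. ∎

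Since $\det Q=1$, the quantities $Q$, $Q^{-1}$ and $|F|$ are uniformly bounded. In particular $|P|$ is comparable to $|\nabla Q|$. We also have
$$|Q-I|\le Ce^{-4t}. \tag{8}$$
Here and below, $c$ and $C$ are positive constants that may depend on the solution but not on time.

Put $K=55^{1/3}$, so that (P) reads $\operatorname{tr}Q<K$.

**Proposition 3.** *Along (1),*
$$L\operatorname{tr}Q\le-\tfrac13(K-\operatorname{tr}Q)|\tau|^2-\lambda_{\min}(Q)\big(|P|^2-\tfrac25|\tau|^2\big).$$

*Proof.* Diagonalise $Q$, and set
$$\beta_i=\tfrac23(|\tau|^2-|z_i|^2),\qquad \gamma_i=n_i-\tfrac13|z_i|^2\ge0.$$
By (2) and $\operatorname{tr}Q\operatorname{tr}Q^{-1}\ge9$,
$$L\operatorname{tr}Q\le\tfrac13|\tau|^2\operatorname{tr}Q-\sum q_i(\beta_i+\gamma_i).$$
We have $\sum\gamma_i=\frac1{15}|\tau|^2+(|P|^2-\frac25|\tau|^2)$, and the bracket is non-negative by (6). Choose $0\le\gamma_i'\le\gamma_i$ with $\sum\gamma_i'=\frac1{15}|\tau|^2$. It suffices to prove
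$$\sum q_i(\beta_i+\gamma_i')\ge\tfrac K3|\tau|^2. \tag{9}$$

We may assume $|\tau|=1$. Put $x=|z_1|^2\le\frac23$. Then
$$(|z_2|^2-|z_3|^2)^2=\langle z_1,z_2-z_3\rangle^2\le x(2-3x).$$
Consequently
$$\prod(1-|z_i|^2)\ge(1-x)\frac{(1+x)^2-x(2-3x)}4=\frac{25}{108}+\Big(\frac23-x\Big)\Big(x-\frac16\Big)^2\ge\frac{25}{108}.$$
Thus $\prod\beta_i\ge\frac{50}{729}$. Since $0<\beta_i\le\frac23$,
$$\prod(\beta_i+\gamma_i')\ge\frac{50}{729}\Big(1+\frac32\cdot\frac1{15}\Big)=\frac{55}{729}.$$
The arithmetic–geometric mean inequality and $q_1q_2q_3=1$ now give (9). ∎

If (P) holds initially, the maximum principle shows that $\max\operatorname{tr}Q$ is non-increasing. The function $w=K-\operatorname{tr}Q$ then satisfies
$$c\le w\le C,\qquad Lw\ge\tfrac13|\tau|^2w,\qquad Lw\ge c|P|^2. \tag{10}$$
The coefficient $\frac13$ here matches the only negative term in (3).

We also need a subsolution that compares $Q$ with another section.

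**Lemma 4.** *Let $B$ be a section of $S^2E$ with $LB=0$ and $C_0^{-1}I\le B\le C_0I$. There is an integer $\ell$ such that $\varphi=\operatorname{tr}\big((BQ)^\ell\big)$ satisfies*
$$L\varphi\le-c|P|^2+C|\nabla B|^2+C .$$
*Here $\ell,c,C$ depend only on $C_0$ and the bounds for $Q$.*

*Proof.* At a given point, choose the frame so that $G=Q^{1/2}BQ^{1/2}$ equals $\operatorname{diag}(h_i)$. There is a uniform $\delta\in(0,1]$ with $h_a\ge\delta h_b$ for all $a,b$. Take $\ell\ge1+1/\delta$.

Expand $L\varphi$ by the chain rule. The terms containing $\nabla B$, together with the zeroth-order terms of (2), contribute at most $C(|\nabla B||P|+|\nabla B|^2+1)$.

For the other terms, note that replacing $Q$ by $Q^{1/2}(I+Y)Q^{1/2}$ turns $\varphi$ into $\operatorname{tr}\big((G+GY)^\ell\big)$. These terms therefore equal $\ell$ times
$$\sum_ih_i^\ell N_{ii}-\sum_{a,b}|P_{ab}|^2\sum_{r=1}^{\ell-1}h_a^rh_b^{\ell-r}.$$
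When $a\ne b$, keep only the term $r=\ell-1$. By (7), the expression is at most
$$\sum_ih_i^\ell\Big(\tfrac12|z_i|^2-\ell|p_i|^2-(1+\delta)(|b_j|^2+|b_k|^2)\Big).$$
Young's inequality gives
$$\tfrac12|z_i|^2\le\big(\tfrac12+\tfrac1\delta\big)|p_i|^2+\big(1+\tfrac\delta2\big)(|b_j|^2+|b_k|^2).$$
So the expression is at most $-\frac\delta2\sum h_i^\ell n_i\le-c|P|^2$. Absorbing the cross term $C|\nabla B||P|$ finishes the proof. ∎

## 4. The gradient estimate

**Proposition 5.** *If $A(0)$ satisfies (P), then $|\nabla Q|^2\le Ce^{-4t}$ on $X\times[0,T)$.*

*Proof.* **Step 1: Bochner inequalities.** For any time-dependent section $B$ of $S^2E$, commuting derivatives gives
$$\begin{aligned}L|\nabla B|^2={}&-2|\nabla^2B|^2+2\langle\nabla LB,\nabla B\rangle-(\partial_tg+2\operatorname{Ric})(\nabla B,\nabla B)\\&+O\big(|F||\nabla B|^2+|\partial_tA||B||\nabla B|\big).\end{aligned}$$
The usual term involving $d_A^*F$ vanishes because $F$ is self-dual.

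First take $B=Q$. Proposition 1 gives $|\nabla LQ|\le C(|\nabla^2Q||\nabla Q|+|\nabla Q|^3+|\nabla Q|)$. Hence
$$L|\nabla Q|^2\le C(1+|\nabla Q|^2)|\nabla Q|^2. \tag{11}$$

Next suppose that $B$ is bounded and $LB=0$. By (3), the function $y=|\nabla B|^2$ satisfies
$$Ly\le-2|\nabla^2B|^2+\big(\tfrac13|\tau|^2+C\big)y+C|P|^2 .$$
We have
$$L\frac yw=\frac{Ly}w-\frac{y\,Lw}{w^2}+\frac{2\langle\nabla y,\nabla w\rangle}{w^2}-\frac{2y|\nabla w|^2}{w^3}.$$
Since $|\nabla y|\le2\sqrt y\,|\nabla^2B|$, the last two terms total at most $2|\nabla^2B|^2/w$. By (10), the second term cancels the contribution of $\frac13|\tau|^2y$. Thus
$$L(y/w)\le C\,y/w+C|P|^2. \tag{12}$$

**Step 2: Heat-kernel averages.** Fix $(x,t)$. For a function $f$ on space-time and $0\le\sigma\le t$, solve $Lu=0$ with $u=f$ at time $t-\sigma$, and put $[f]_\sigma=u(x,t)$. This is the average of $f(\cdot,t-\sigma)$ against a probability measure. Duhamel's formula reads
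$$[f]_0=f(x,t),\qquad \frac d{d\sigma}[f]_\sigma=-[Lf]_\sigma .$$
Put
$$m(\sigma)=[\,|P|^2\,]_\sigma,\qquad \mathcal I(\sigma)=\int_0^\sigma m.$$
By (10) and $\operatorname{tr}Q\ge3$,
$$\mathcal I(\sigma)\le C\big([\operatorname{tr}Q]_\sigma-3\big)\le C. \tag{13}$$

**Step 3: Hole filling.** Fix $0<\sigma\le\min(t,1)$. Solve the linear equation $LB=0$ on $[t-\sigma,t]$, with $B=Q^{-1}$ at time $t-\sigma$. The set
$$\{B:\ C_0^{-1}I\le B\le C_0I,\ \det B\ge1\}$$
is closed, convex and SO(3)-invariant. For a uniform $C_0$ it contains the initial values, so Hamilton's maximum principle for systems [Ha] keeps $B$ in it.

Averaging (12), and using (13) and Gronwall's inequality, we get
$$[\,|\nabla B|^2\,]_{\sigma'}\le C\big(m(\sigma)+1\big)\qquad\text{for }0\le\sigma'\le\sigma .$$
The function $\varphi$ of Lemma 4 equals $3$ at time $t-\sigma$. It is at least $3$ afterwards, because $BQ$ has positive eigenvalues and determinant at least 1. Therefore
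$$0\le\varphi(x,t)-[\varphi]_\sigma=\int_0^\sigma[L\varphi]_{\sigma'}\,d\sigma'\le-c\,\mathcal I(\sigma)+C\sigma\big(m(\sigma)+1\big).$$

Since $m=\mathcal I'$, this gives $\mathcal I+\sigma\le C_1\sigma(\mathcal I+\sigma)'$, with $C_1$ independent of $x,t,\sigma$. So $\sigma^{-\vartheta}(\mathcal I+\sigma)$ is non-decreasing for $\vartheta=1/C_1$. Fix $0<t_0<\min(T,1)$. By (13),
$$\mathcal I(\sigma)\le C(\sigma/t_0)^\vartheta\qquad\text{whenever }\sigma\le t_0\le t. \tag{14}$$

**Step 4: Conclusion.** Let $t_1<T$. Let $\Lambda$ be the maximum of $|\nabla Q|^2$ on $X\times[0,t_1]$, attained at $(x,t)$. Suppose that $\Lambda$ exceeds both $1/t_0$ and the maximum on $X\times[0,t_0]$. Then $t>t_0$.

By (11), $m(\sigma)\ge c\Lambda e^{-C\Lambda\sigma}$. Together with (14), this gives
$$c\le\mathcal I(1/\Lambda)\le C(\Lambda t_0)^{-\vartheta}.$$
So $\Lambda$ is bounded independently of $t_1$.

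Now (11) reads $L|\nabla Q|^2\le C|\nabla Q|^2$. At any $(x,t)$ with $t\ge1$, this and (13), (8) give
$$|\nabla Q|^2(x,t)\le C\,\mathcal I(1)\le Ce^{-4t}.\qquad∎$$

## 5. The curvature estimate

Put $U_1=\nabla Q$ and $U_k=(\nabla^kQ,\nabla^{k-2}\mathrm{Rm})$ for $k\ge2$.

**Lemma 6.** *Suppose that $\Lambda\ge1$, and that $|U_1|^2\le\Lambda$ and $|U_2|\le\Lambda$ on $X\times[t-\Lambda^{-1},t]$. Then $|U_k|\le C_k\Lambda^{k/2}$ at time $t$.*

*Proof.* This is Shi's argument. Give $U_k$ weight $k$. By Proposition 1, $\nabla F$ and $\partial_tA$ are linear in $U_1$, while $LQ$ and $\partial_tg+2\operatorname{Ric}$ are at most quadratic in $U_1$. Differentiate these equations and use the standard variation formula for $\mathrm{Rm}$. This shows that $LU_k$ is a sum of products of $U_1,\dots,U_{k+1}$ of total weight at most $k+2$, with bounded coefficients.

Rescale the metric and time by $\Lambda$. The coefficients stay bounded, since $\Lambda\ge1$. Let $k\ge3$, and suppose that $U_1,\dots,U_{k-1}$ are bounded from rescaled time $t'$ onwards. Counting weights gives
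$$|LU_k|\le C(|U_{k+1}|+|U_k|+1),\qquad |LU_{k-1}|\le C(|U_k|+1).$$
Hence $L|U_k|^2\le C(|U_k|^2+1)$ and $L|U_{k-1}|^2\le-|U_k|^2+C$. For large $C'$, the maximum principle bounds $(t-t')|U_k|^2+C'|U_{k-1}|^2$. The lemma follows by induction. ∎

We will also use the interpolation inequality
$$\sup|\nabla U|^2\le C\sup|U|\,\sup|\nabla^2U|. \tag{15}$$
It holds for tensors on any complete manifold, by restriction to geodesics.

**Proposition 7.** *If $|\nabla Q|^2\le Ce^{-4t}$ on $X\times[0,T)$, then every $U_k$ is bounded there.*

*Proof.* **Step 1: Non-collapsing.** By (3) and (8),
$$\partial_tg=-2\operatorname{Ric}+6g+\mathcal E,\qquad|\mathcal E|\le Ce^{-4t}.$$
Consider Perelman's functional
$$\mathcal W(g,f,r)=\int\big(r(R+|\nabla f|^2)+f-4\big)u\,\mu,\qquad u=(4\pi r)^{-2}e^{-f},\quad\int u\,\mu=1 .$$
Put $\mathcal S=\operatorname{Ric}+\nabla^2f-g/(2r)$. For variations fixing $u\mu$, the first variation is [KL, §12]
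$$\delta\mathcal W=\int\langle(\delta r)g-r\,\delta g,\ \mathcal S\rangle\,u\mu.$$

Fix $t_0\in(0,T)$. Given $t_1\in[t_0,T)$, prescribe $r(t_1)\in(0,\frac16]$ and $u(t_1)$. Solve $r'=6r-1$ and $\partial_t(u\mu)=-(\Delta u)\mu$ backwards in time. After pulling back by the flow of $-\nabla f$, the variation formula gives
$$\frac{d\mathcal W}{dt}=\int\big(2r|\mathcal S|^2-r\langle\mathcal E,\mathcal S\rangle\big)u\mu\ge-\frac r8\sup|\mathcal E|^2 .$$
Here $0<r\le\frac16$ throughout, and $r(0)\ge\frac16(1-e^{-6t_0})$. It follows that $\inf_f\mathcal W(g(t_1),f,r)\ge-C$ for all $t_1\ge t_0$ and $r\le\frac16$.

The scalar curvature is bounded by Proposition 1. An entropy lower bound and a scalar curvature upper bound imply non-collapsing [KL, §13]. So there are $\kappa,\rho_0>0$ with
$$\operatorname{Vol}B_{g(t)}(x,\rho)\ge\kappa\rho^4\qquad\text{for }\rho\le\rho_0,\ t\ge t_0. \tag{16}$$

**Step 2: Blow-up.** By Lemma 6 it suffices to bound $U_2$. If it is unbounded, choose $(x_n,t_n)$ with
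$$\Lambda_n=|U_2|(x_n,t_n)=\max_{X\times[0,t_n]}|U_2|\to\infty ,$$
and put $g_n=\Lambda_ng(t_n)$. By Lemma 6 and (16), a subsequence of $(X,g_n,x_n)$ converges smoothly to a complete pointed manifold $Y$ with Euclidean volume growth.

In $g_n$-norms we have $|F|=O(\Lambda_n^{-1})$ and $|\nabla Q|=O(\Lambda_n^{-1/2})$. By (15), $|\nabla^2Q|\to0$. So $|\mathrm{Rm}|=1$ at the base point of $Y$.

The first two covariant derivatives of the homothety $\Lambda_n\Sigma\colon E\to\Lambda^+$ also tend to zero. Hence $\Lambda^+Y$ is flat. The universal cover $\tilde Y$ is therefore hyperkähler and non-flat, with Euclidean volume growth.

We use two published results.

- A complete Ricci-flat 4-manifold with Euclidean volume growth has square-integrable curvature [CN], and is therefore asymptotically locally Euclidean [BKN].
- A non-flat asymptotically locally Euclidean hyperkähler 4-manifold has a class in $H_2$ on which one of its Kähler forms $\omega_1,\omega_2,\omega_3$ has nonzero period [Kr].

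By the Hurewicz theorem, this class is spherical. So there is a smooth map $\psi$ from the closed disc $\mathbb D$ to $\tilde Y$, constant on $\partial\mathbb D$, with
$$\Big(\int_{\mathbb D}\psi^*\omega_i\Big)_{i=1,2,3}\ne0. \tag{17}$$

**Step 3: The periods vanish.** Project $\psi$ to $Y$ and transplant it to $X$. This gives maps $\psi_n\colon\mathbb D\to(X,g_n)$ with bounded derivative, constant on $\partial\mathbb D$.

Trivialise $\psi_n^*E$ by radial parallel transport. The connection forms $a_i$ are then $O(\Lambda_n^{-1})$, so
$$\psi_n^*F_i=da_i+O(\Lambda_n^{-2}).$$
The holonomy around $\partial\mathbb D$ is trivial. Expanding it to first order gives $\oint a_i=O(\Lambda_n^{-2})$. By Stokes' theorem, $\int_{\mathbb D}\Lambda_n\psi_n^*F_i\to0$.

On the other hand, consider the three sections $\Lambda_nF_i$ of $\psi_n^*\Lambda^+$. Their Gram matrix is $2Q$, and their covariant derivatives are $O(\Lambda_n^{-1/2})$. They therefore subconverge uniformly to a parallel frame of $\psi^*\Lambda^+\tilde Y$. Such a frame is an invertible constant linear combination of the $\omega_i$. This contradicts (17). ∎

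## 6. Proofs of the theorems

*Proof of Theorem B.* Existence is Proposition 2, and (1) was proved in §3.

Suppose that $T<\infty$ and that $|\nabla Q|$ is bounded. Then Proposition 7 applies, so $\partial_tA$, $\partial_tg$ and all their covariant derivatives are bounded. Hence $A(t)$ and $g(t)$ extend smoothly to $t=T$, with $g(T)$ non-degenerate. The bounds on $Q^{\pm1}$ show that $A(T)$ is positive definite. Proposition 2 then continues the solution, contradicting maximality. So $T<\infty$ forces $|\nabla Q|$ to be unbounded.

Now assume (P). Proposition 5 and the previous paragraph give $T=\infty$. By Propositions 5 and 7 and (15), every $\nabla^kQ$ with $k\ge1$ decays exponentially. Recall that $\partial_tA=\alpha$ is linear in $\nabla Q$, and that $\partial_tg$ is linear in $d_A\alpha$. So both decay exponentially, with all their derivatives.

Thus $A(t)$ converges exponentially in $C^\infty$ to a positive definite connection. The limit has $Q=I$ by (8). This proves (3).

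Finally, take arbitrary initial data and suppose $T>\frac12$. At time $\frac12$, the eigenvalues of $Q$ are at most $\coth^2 1<1.73$, and their product is 1. By convexity in the variables $\log q_i$,
$$\operatorname{tr}Q\le2(1.73)+(1.73)^{-2}<3.8<55^{1/3}.$$
So (P) holds at time $\frac12$, and (3) applies from then on. This proves (2). ∎

*Proof of Theorem A.* By Theorem B(3), the flow joins $A$ to a perfect positive definite connection $A_\infty$. Since the convergence is exponential, the path can be reparametrised smoothly over a closed interval.

The metric of $A_\infty$ is anti-self-dual and Einstein, and $A_\infty$ is its Levi-Civita connection on $\Lambda^+$ [FKP, §2.4]. Its scalar curvature is $12$ by Proposition 1. By Hitchin's theorem [Hi], it is the standard metric on $S^4$ or $\overline{\mathbb{CP}}{}^2$. The associated symplectic manifold is therefore the standard $\mathbb{CP}^3$ or $F(\mathbb C^3)$.

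Along the path, the symplectic forms on $Z$ all represent the first Chern class of the vertical tangent bundle [FKP, §4.1]. By Moser's theorem they are symplectomorphic. ∎

**Remark.** Sections 3 and 4 also apply to the hypersymplectic flow, with the zeroth-order terms of (2) and (3) deleted and the decay statements omitted. So $\max\lambda_{\max}(Q)$ is non-increasing along every hypersymplectic flow on a closed 4-manifold. If $\operatorname{tr}Q<55^{1/3}$ initially, then $|\nabla Q|$ stays bounded, and that flow exists for all time by [FY1, Theorem 1.3]. This replaces the smallness hypothesis of [FY2, Theorem 4.10] by quarter-pinching.
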